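\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{Khovanov homology detects exotic closed, simply connected $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ren and Willis used the Khovanov skein lasagna module to detect exotic $4$-manifolds with boundary, and Nahm asked whether Khovanov homology can also detect closed, simply connected ones. We show that it can: the skein lasagna module of the elliptic surface $E(n)$ is nonzero for every $n\ge2$. In particular, it distinguishes $K3\#\overline{\CP}$ from $3\CP\#20\overline{\CP}$, and the proof uses no analysis. Unlike the Bauer--Furuta invariant, this obstruction survives any number of connected sums. For instance, no connected sum of $K3$ surfaces has an $S^2\times S^2$ summand.
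\end{abstract}
\maketitle

\section{Introduction}

Ren and Willis \cite{RW} showed that the Khovanov skein lasagna module $\cS_0^2$ of Morrison, Walker, and Wedrich \cite{MWW} detects exotic smooth structures on compact, orientable $4$-manifolds, so that such structures can be found without analysis. Nahm \cite{Na1,Na2} then gave shorter arguments and treated Mazur manifolds. All of these examples have boundary, and Nahm asked \cite[Question 1.3]{Na1} whether Khovanov homology can tell apart homeomorphic closed, simply connected $4$-manifolds. In this paper we show that the answer is yes.

The module $\cS_0^2(X)$ vanishes if $X$ contains a sphere of positive self-intersection \cite[Theorem 1.4]{RW}; see also \cite{SZ}. The problem is therefore to prove nonvanishing for a closed, simply connected manifold with $b^+>0$. Let $E(n)$ be the simply connected elliptic surface with Euler characteristic $12n$ and no multiple fibers, so that $E(2)=K3$.

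\begin{thm}\label{thm:main}
For every $n\ge2$, we have $\cS_0^2(E(n);\Q)\neq0$.
\end{thm}

\begin{thm}\label{thm:sums}
Let $X=E(n_1)\#\cdots\#E(n_r)\#k\overline{\CP}$, where $r\ge1$, $k\ge0$, and all $n_i\ge2$.
\begin{enumerate}
\item $\cS_0^2(X;\Q)\ne0$. Hence $X$ contains no smoothly embedded sphere of positive self-intersection, and it has no $\CP$ or $S^2\times S^2$ summand.
\item If $X$ is not spin, then it is homeomorphic to a connected sum of copies of $\CP$ and $\overline{\CP}$, and $\cS_0^2$ distinguishes the two manifolds.
\item No knot with nonnegative maximal Thurston--Bennequin number bounds a smooth, nullhomologous disk in $X\setminus\operatorname{int}B^4$.
\end{enumerate}
\end{thm}

For $r=1$, the manifolds in (2) are known to be exotic by Donaldson's work \cite{Don}. For $r\ge2$ their Donaldson and Seiberg--Witten invariants vanish, and Bauer's nonvanishing theorem for connected sums \cite{Bau} reaches at most four summands. As far as we know, for $r\ge5$ they were not known to be exotic by any method. The $11/8$-conjecture predicts that $\#^rK3$ has no $S^2\times S^2$ summand, and (1) confirms this for all $r$. By (3), the untwisted positive Whitehead double of the right-handed trefoil, which is topologically slice, is not smoothly H-slice in any $\#^rK3$. This answers a question of Konno, Miyazawa, and Taniguchi \cite{KMT}.

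Both theorems are proved in Section~\ref{sec:exotic}. We use Lee's deformation over $\C[t]$. If $\cS_0^2(E(n))$ vanished, then every class in the deformed module would be divisible by every power of $t$, and we rule this out in three steps. In Section~\ref{sec:disk} we bound the degrees in the module of the complement of a fiber. In Section~\ref{sec:cut} we express an arbitrary class, in the manner of Mayer and Vietoris, in terms of complements of several parallel fibers. In Section~\ref{sec:exotic} we show that only complements of single fibers contribute in the relevant homological degree.

Each step holds only after applying operators $u-\eta$, where $\eta$ is a scalar and $u$ translates part of a link around a torus. The key point is that these operators are injective on the part of Lee homology that we follow, because $u$ shifts homology classes by an essential torus. This is where $n\ge2$ is used.

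Our tools are the $2$-handle formula of Manolescu and Neithalath \cite{MN}, in the form given by Hogancamp, Rose, and Wedrich \cite{HRW}, and the projectors of Cooper and Krushkal \cite{CK} and of Rozansky \cite{Roz}. The calculation in Section~\ref{sec:disk} is a version of the product-to-sum formula of Frohman and Gelca \cite{FG}, whose categorification was studied with translations by Queffelec and Wedrich \cite{QW}. Our treatment of full twists is close in spirit to Ren's \cite{Ren}. The reduction to linear links in Section~\ref{sec:cut} parallels Carrega's work on the skein module of $T^3$ \cite{Car}, and the diffeomorphisms in Lemma~\ref{lem:MW} are smooth Mordell--Weil translations, as in \cite{FL}.

Our method only controls certain homology classes of square zero, and it does not settle the following questions.

\begin{question}
Is the lasagna $s$-invariant \cite{RW} of $K3$ finite in every homology class?
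\end{question}

\begin{question}
Can $\cS_0^2$ distinguish infinitely many smooth structures on a closed, simply connected $4$-manifold?
\end{question}

\subsection*{Conventions}
Complex surfaces have the complex orientation. Links are framed and unoriented, and cobordisms may be dotted and nonorientable. We write $Kh$ for Khovanov homology over $R=\C[t]$ with Frobenius algebra $R[x]/(x^2-t)$.

We use a bigrading $(h,\delta)$ in which $1$, $x$, and $t$ have bidegrees $(0,-1)$, $(0,1)$, and $(0,4)$. In a blackboard framed diagram, the two resolutions of a crossing are placed in bidegrees $(\pm\frac12,0)$, with the oriented resolution of a positive crossing in $h=\frac12$. The differential has bidegree $(1,1)$. Lowering the framing by one shifts the bidegree by $(-\frac12,1)$. A cobordism $\Sigma$ over which the framing extends has bidegree $(0,-\chi(\Sigma)+2\#\mathrm{dots})$. At $t=0$ this is the theory $KhR_2$ of \cite{MWW,RW}, normalized as in \cite{RSWWZ}, with $\delta=h+q$.

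\section{Khovanov homology and links in the boundary of a $2$-handlebody}\label{sec:prelim}

In this section we recall the deformed $2$-handle formula and extend it to links that pass through projectors.

\subsection{The Kirby color}
Let $Z$ be obtained from $B^4$ by attaching $2$-handles along a link $K$, and let $L\subset S^3\setminus K$ be a link. For a vector $r$ of nonnegative integers, let $K^r$ be the corresponding cable. Two adjacent parallel strands bound an annulus, with or without a dot, and this gives maps from the cable with two fewer strands. Take $Kh(L\cup K^r)$, lower $\delta$ by $\sum r_i$, divide by the images of the undotted annuli, and take the colimit along the dotted annuli. We call the result $\cS(Z;L)$. If the same construction is applied to a further link $K'\subset\partial Z$, then we write $\cS(Z;L\cup\omega K')$.

The module $\cS(Z;L)$ is a direct sum over the parities of $r$. Every map below sends a summand into a summand, and we always work in one summand at a time. We use the following facts.

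\begin{enumerate}
\item[(K1)] The undotted annuli generate an action of a semisimple Temperley--Lieb category \cite{GLW,HRW}. So the quotient above is a direct summand, the image of the symmetrizer, and the construction preserves exact sequences. In the quotient, a braiding of parallel strands acts by a sign, and the dotted annuli at all places in a cable agree up to sign.

\item[(K2)] A cobordism in $I\times\partial Z$ induces a map on $\cS(Z;-)$. Up to sign, these maps are functorial and isotopy invariant, and they obey the sphere and neck-cutting relations.

\item[(K3)] A crossing of $L$, with resolutions $L_0$ and $L_1$, gives an exact triangle
\[
\cS(Z;L_1)\to\cS(Z;L)\to\cS(Z;L_0)\to\cS(Z;L_1),
\]
whose maps are induced by bands. A split unknot tensors the module with $R[x]/(x^2-t)$.

\item[(K4)] The Lee specialization $\cS(Z;L)/(t-1)$ has a basis $e_\beta$, indexed by the classes $\beta\in H_2(Z,L)$ whose boundary is an orientation of $L$. The vector $e_\beta$ has degree $h=\beta^2/2$, where $\beta^2$ is computed with the framing. A cobordism $\Sigma$ sends $e_\beta$ to a sum of nonzero multiples of $e_{\beta+[\Sigma]}$, one for each orientation of $\Sigma$ compatible with $\beta$.

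\item[(K5)] If $\cS_0^2(Z;\Q)=0$, then multiplication by $t$ is surjective on $\cS(Z):=\cS(Z;\emptyset)$.
\end{enumerate}

The argument for (K2) is that of \cite[Theorem 1.1]{MN}. A generic cobordism meets the belt circles in finitely many points. Replacing a small disk around each point by a new parallel copy of $K$ gives a cobordism in $I\times S^3$. An isotopy changes this cobordism by isotopies, braidings, and finger moves across a belt circle. Isotopies in $I\times S^3$ only change the sign, also for nonorientable surfaces \cite[Section 3]{LS}, and braidings are covered by (K1). By neck-cutting, a finger move contributes a dotted annulus plus a term containing an undotted annulus.

Fact (K4) follows from the description of Lee homology by orientations \cite{Ras,LS}, since the symmetrizer leaves one generator for each signed count of the strands; compare \cite[Section 4]{RW}. For (K5), the same construction at $t=0$ computes the summands of $\cS^2_0$ \cite[Theorem C]{HRW}, and by (K1) it fits into a long exact sequence with multiplication by $t$.

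\emph{From now on, every loop of links is traversed eight times.} The square of a loop preserves each summand. So the eighth power has no sign ambiguity, and it commutes exactly with every map that commutes with the loop up to sign. Likewise, a family of isotopies parametrized by a torus gives an honest action of the fundamental group of the torus.

\subsection{Projectors}
We use two complexes of crossingless tangles on $k$ strands. Both lie in degrees $h\le0$, and we write $1$ for the identity tangle.

The Cooper--Krushkal projector $J$ \cite{CK} has degree $0$ term $1$. All of its other terms have turnbacks, and its composite with a turnback is contractible. So there is a triangle $Q\to1\to J$, where $Q$ lies in degrees $h\le0$ and all terms of $Q$ have turnbacks.

Rozansky's projector $P$ \cite{Roz} is the bar resolution of the arc ring, and it is zero if $k$ is odd. Its terms have no through-strands. There is a triangle $P\to1\to\bar P$, and the composite of $\bar P$ with any crossingless matching is contractible. For $k=0$ we have $\bar P=0$.

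A \emph{cut} for a link is an embedded disk whose boundary misses the link. Different cuts are required to be disjoint. We insert $P$, $1$, or $\bar P$ on the strands passing through each cut. With $P$ at every cut, this is the homology of Rozansky and Willis \cite{Roz,Wil}, whose functoriality is studied in \cite{RSWWZ}. We only need the following simpler statement, in which no strand crosses the boundary of a cut.

\begin{lem}\label{lem:cuts}
A link in $\mathbb R^3$ with $m$ cuts has a homology group for each labeling $\epsilon\in\{P,1,\bar P\}^m$. Each cut gives a long exact sequence, and a cut labeled $1$ may be erased. A cobordism along which the cuts move by an isotopy induces maps that respect these sequences. Up to one overall sign, the maps are functorial and isotopy invariant.
\end{lem}

\begin{proof}
The cuts are treated independently, so suppose that there is one. By an ambient isotopy, turn a neighborhood of the cut into a very thin tube, which the link enters and leaves only through its ends. In a generic diagram, call a cross-section of the tube a \emph{position} if the nearby diagram consists of parallel strands of the tube and nothing else. For a finite set $A$ of positions, let $C_A$ be the complex with $P$ inserted at each of them.

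If $\emptyset\ne A\subset A'$, then $C_{A'}\to C_A$ is a quasi-isomorphism. It suffices to check this when one position is added. The cone then has $\bar P$ at the new position. Filter it by the terms of $P$ at an adjacent old position. For each term, the part of the link in the tube between the two positions is a tangle with all of its endpoints on $\bar P$. We can retract this tangle along the tube and resolve it into crossingless matchings, so the term is acyclic.

Hence the arrows $C_A\to C_\emptyset$, for $A\neq\emptyset$, are canonically isomorphic in the derived category of arrows. The three groups are the homologies of the source, target, and cone. If the tube is thin enough and the movies are finely subdivided, then each elementary cobordism and each movie move takes place away from some position. Bar-Natan's maps and homotopies are local, so they commute strictly with $P\to1$ at all such positions. The lemma now follows from his functoriality theorem \cite{BN}.
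\end{proof}

We also need to look inside a projector while it moves. A \emph{box} is a small ball in which we insert an arbitrary bounded above complex of crossingless tangles, called its \emph{label}.

\begin{lem}\label{lem:box}
A movie that carries boxes along induces maps that are natural in the labels. If each label is a crossingless tangle, a braid, or the projector $P$ of a cut, then the map is a nonzero multiple of the usual one.
\end{lem}

\begin{proof}
Keep the boxes upright in the diagram. This is also possible for our loops, since they are traversed an even number of times. The only new move passes a strand over or under a box. Its two sides are functors $\Phi_0,\Phi_1$ from crossingless tangles to complexes, and Reidemeister moves give equivalences $f_u:\Phi_0(u)\to\Phi_1(u)$. These commute with each cobordism $\Sigma:u\to u'$ up to sign.

To remove the signs, orient the endpoints of the box alternately and compare Lee generators. By the formulas in \cite{Ras}, the sign has the form $\eta^{\deg\Sigma}c(u)/c(u')$ with $\eta^4=1$. So it disappears if we rescale each $f_u$ according to $u$ and its grading shift.

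After composing with an invertible braid, $\Phi_0(u)$ is a single crossingless tangle. Thus the homology of $\operatorname{Hom}(\Phi_0(u),\Phi_1(u'))$ is concentrated in $h=0$. The obstructions to extending the $f_u$ to a homotopy coherent natural transformation lie in negative degrees, so they vanish. This defines the move naturally on all labels.

For a braid, an equivalence between the two sides is unique up to a scalar \cite{BN}. For the projector of a cut, insert a second $P$ at another position, and use naturality for $P\to1$ in the box.
\end{proof}

Fix a point $*$ at infinity. By Lemma~\ref{lem:cuts}, facts (K1)--(K3) also hold for links with cuts in $\partial Z\setminus\{*\}$, provided that the cuts stay in $\partial B^4$ and their boundaries miss $K$. The cables may pass through the cuts. Indeed, the proofs use isotopies, the local relations, and the formula for a braiding in terms of annuli. That formula is obtained by carrying one crossing around the cable, so it holds by Lemma~\ref{lem:box}. All signs can be read off from the labeling $(1,\dots,1)$.

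\subsection{Negligible modules}\label{subsec:negl}
Let a group $\Gamma$ act, up to scalars, on a complex vector space $M$, and let $\ell:\Gamma\to\Z$ be a nonzero homomorphism. A \emph{binomial} is an operator $u-\eta$ with $u\in\Gamma$, $\ell(u)\ne0$, and $\eta\in\C^*$. We say that $M$ is \emph{negligible} if each of its elements is killed by a product of binomials. This property passes to invariant subspaces, quotients, extensions, sums, and colimits, along any maps that commute with $\Gamma$ up to scalars.

In our applications $\Gamma$ acts by movies. An element of $\cS$ is represented at a finite stage of the colimit. To say that a product of binomials kills it is to say that a certain finite composite of symmetrizers, dotted annuli, and differences of movie maps kills the representative. In this form the definition makes sense for any label in a box that misses the cables. The annuli can be taken to avoid the box, and the scalars in Lemma~\ref{lem:box} only change the constants $\eta$.

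\begin{lem}\label{lem:terms}
In an exact sequence induced by a triangle of labels, a group is negligible if both of its neighbors are. The module with label $C$ is negligible in a given bidegree if the module of each term of $C$ is negligible in the bidegree in which it contributes.
\end{lem}

\begin{proof}
The composites just described are natural in the label by Lemma~\ref{lem:box}, which gives the first statement. The second follows by induction, since every class comes from a bounded subcomplex of $C$.
\end{proof}

\section{Khovanov homology and elliptic fibrations over the disk}\label{sec:disk}

Let $T=\mathbb R^2/\Z^2$, with coordinate circles $a$ and $b$ meeting at the point $o$. The surface $E(n)$ is a Lefschetz fibration with fiber $T$ and $12n$ vanishing cycles $a,b,a,b,\dots$; see \cite[Chapter 8]{GS} for this and the facts below. We denote the class of the fiber by $F$. Let $N$ be the cusp neighborhood, which contains the first two critical points. It is the $0$-trace of the right-handed trefoil, and $H_2(N)=\Z F$. Its boundary is a $T$-bundle whose monodromy $\phi$ satisfies $\det(\phi-1)=1$.

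A \emph{stack} is a link in $T\times I\subset\partial N$ whose components are linear curves on distinct fibers, framed by the fibers. Let $Z$ be obtained from $N$ by attaching $2$-handles along some components of a stack, with framings lowered by one, and let $G$ be the rest of the stack. Each component can be translated around its own fiber. So the group
\[
\Lambda=\textstyle\bigoplus_iH_1(T),
\]
with one summand for each component of the whole stack, acts on $\cS(Z;G)$.

A class $\beta\in H_2(Z,G)$ has a multiplicity on each handle and on each component of $G$, and these give classes $\lambda_i\in H_1(T)$. Define
\[
\ell_\beta:\Lambda\to\Z,\qquad\ell_\beta(u)=\textstyle\sum_i\lambda_i\cdot u_i.
\]
Up to a universal nonzero factor, the translation $u$ changes $\beta$ by $\ell_\beta(u)F$.

\begin{prop}\label{prop:disk}
Let $\Gamma$ act through a homomorphism $\Gamma\to\Lambda$, and let $\ell:\Gamma\to\Z$ be nonzero. Suppose that $\beta^2/2\le h_0$ for every class $\beta$ as in \textup{(K4)} such that $\ell_\beta|_\Gamma$ is a nonzero rational multiple of $\ell$. Then $\cS^{h,\delta}(Z;G)$ is negligible if $h>h_0$, and also if $h=h_0$ and $\delta<0$.
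\end{prop}

By (K3), the statement for $h>h_0$ remains true if we add split, $0$-framed unknots to $G$. We begin the proof with a single curve.

\begin{lem}\label{lem:cusp}
The module $\cS(N;a)$ vanishes for $h>-\frac12$, and also for $h=-\frac12$ and $\delta<0$.
\end{lem}

\begin{proof}
Draw the fiber surface $T_0\subset T$ of the trefoil as a disk with two bands, with cores $a$ and $b$. Each band has a negative full twist, and the bands cross each other once. Let $\gamma\subset T_0$ be a multicurve that runs $k$ times over the first band and $l$ times over the second, with $k$ odd and $l$ even. We claim that $Kh(\gamma)$ vanishes for $h>-\frac12$, and that in degree $-\frac12$ it is spanned by images of $Kh(a)$ under cobordisms in $I\times T_0$.

This is clear for $(k,l)=(1,0)$. Otherwise, insert $J$ on both bands. The projector absorbs a framed negative full twist on $k$ strands with the shift
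\begin{equation}\label{eq:twist}
(-k^2/2,\;k),
\end{equation}
because the twist has $k(k-1)$ crossings and lowers $k$ framings. The bands have $kl$ further crossings. So the resulting complex has homology only in degrees
\[
h\le-\tfrac12(k^2+l^2-kl)\le-\tfrac32.
\]
The fiber of the map from the complex of $\gamma$ to this one is built from terms in degrees $h\le0$, each of which is a multicurve with a turnback in a band. After an isotopy in $T_0$, these multicurves have smaller $k+l$. The claim follows by induction.

The cables in the definition of $\cS(N;a)$ are such multicurves, and their images in the colimit are obtained by capping off the copies of $\partial T_0$ in $T$. So $\cS(N;a)$ vanishes for $h>-\frac12$, and in degree $-\frac12$ it is spanned by images of $Kh(a)$ under cobordisms in $I\times T$ from $a$ to $a$. Spheres in $I\times T$ bound balls, so they can be replaced by elements of $R$. All other components have $\chi\le0$. Finally, $a$ is a $(-1)$-framed unknot, so $Kh(a)$ lies in $\delta\ge0$.
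\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:disk} for $Z=N$]
We localize the $\C[\Lambda]$-module $\cS(N;G)$ at a character of $\Lambda$. Translation of a curve along itself acts trivially. So if the localization is nonzero, then on a component of class $v$ the character has the form $u\mapsto\zeta^{v\cdot u}$. We call $\zeta$ the parameter of this oriented component. Suppose that some parameter $\zeta$ is not a root of unity.

Consider adjacent components of classes $v,v'$ with $v\cdot v'=\pm1$ and parameters $\zeta,\zeta'$. Their simultaneous translations determine their separate ones, and they act through $u\mapsto\zeta^{v\cdot u}\zeta'^{\,v'\cdot u}$. The two curves have one crossing, whose resolutions are curves of classes $v\pm v'$. The exact triangle commutes with simultaneous translation. The term $v\pm v'$ survives localization only if the character is trivial on $v\pm v'$, which means that $\zeta'=\zeta^{\pm1}$. So we may orient the second curve so that $\zeta'=\zeta$, and then the triangle gives an isomorphism of localizations
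\begin{equation}\label{eq:merge}
[\cdots|\,v\,|\,v'\,|\cdots]\cong[\cdots|\,v+v'\,|\cdots].
\end{equation}
Here the brackets list the oriented components, and we subtract $\beta^2/2$ from $h$, where $\beta$ is any class bounding this orientation. With this normalization, \eqref{eq:merge} preserves the bigrading.

We may read \eqref{eq:merge} from right to left. Since the Farey graph is connected, we can thus replace a curve with parameter $\zeta$ by several such curves, the outermost of which meets a given neighbor once. So all components have parameter $\zeta$, when suitably oriented.

Next we show that every bracket is isomorphic to $[a]$. By \eqref{eq:merge}, we can split all entries into letters $\pm a$ and $\pm b$, and we can commute $\pm a$ past $\pm b$. We can also insert or delete a pair of opposite letters next to a letter of the other type, as in $[a|b|{-b}]\cong[a+b|{-b}]\cong[a]$. Carrying the outermost letter $v$ around the base of $\partial N$ changes the sum of the entries by $(\phi-1)v$. As $\phi-1$ is invertible, we can make the sum equal to $a$. We then cancel opposite letters until only $a$ remains.

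Let $w$ be an element in one of the bidegrees of the proposition, and let $V$ be the variety of characters on which its annihilator vanishes. By Lemma~\ref{lem:cusp}, each point of $V$ of infinite order lies on one of the finitely many curves $\{\zeta^{\ell_\beta}\}$ with $\beta^2/2>h_0$. The points of finite order are countable, so $V$ lies in the union of these curves and a finite set. For each such $\beta$, the hypothesis gives $u\in\Gamma$ with $\ell_\beta(u)=0$ and $\ell(u)\ne0$, and then $u-1$ vanishes on the curve. Each remaining point is also a zero of some binomial. By the Nullstellensatz, a product of binomials kills $w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:disk} in general]
We use induction on the number of handles. Let $Z$ be obtained from $Z'$ by attaching a handle along $\gamma$, and let $M_k$ be $\cS(Z';G\cup\gamma^k)$ with $\delta$ lowered by $k$. The cable $\gamma^k$ consists of $k$ parallel curves on a fiber, with a framed negative full twist. We prove by induction on $k$ that
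\begin{enumerate}
\item[(i)] $M_k$ is negligible for $h>h_0$;
\item[(ii)] for $h=h_0$ and $\delta<0$, the quotient of $M_k$ by the images of all dotted and undotted annuli is negligible.
\end{enumerate}
Together these imply the proposition for the colimit $\cS(Z;G)$.

Put the twist in a box, and insert the triangle $Q\to1\to J$ in a second box next to it. With label $J$, the twist can be removed at the cost of the shift \eqref{eq:twist}, which cancels the lowering of $\delta$. Each term of $J$ then gives at most $k$ parallel copies of $\gamma$ and some split unknots. Push these copies to distinct fibers. A class $\beta'$ for this stack, with total multiplicity $j$ on the copies, gives a class $\beta$ for $(Z,G)$ with
\[
\ell_\beta|_\Gamma=\ell_{\beta'}|_\Gamma\quad\text{and}\quad\beta'^{\,2}=\beta^2+j^2\le\beta^2+k^2.
\]
So the proposition for $Z'$ applies with the bound $h_0+k^2/2$. The degree $0$ term of $J$ has no unknots, and the other terms lie in negative degrees. By Lemma~\ref{lem:terms}, the module with label $J$ is negligible for $h>h_0$, and for $h=h_0$ and $\delta<0$.

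Each term of $Q$ gives a twisted cable with fewer strands and some split unknots. By induction its module is negligible for $h>h_0$. This proves (i). It also shows that, in the bidegrees of (ii), $M_k$ is spanned by the image of the degree $0$ term of $Q$, up to a negligible quotient. That term maps by cobordisms in a thickened annulus, starting from fewer than $k$ essential circles. By neck-cutting, these are combinations of cobordisms that end with a dotted or undotted annulus. This proves (ii).
\end{proof}

Let $W=E(n)\setminus\nu(T)$ be the complement of a regular fiber. It is obtained from $N$ by attaching $12n-2$ handles along a stack, which lies in a \emph{handle slab} $T\times I$. We need some translations of these handles to act in the presence of an arbitrary link in $\partial W$.

\begin{lem}\label{lem:MW}
The translation group of the handles of $W$ has a subgroup $\Lambda_0$ with the following properties.
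\begin{enumerate}
\item Each $u\in\Lambda_0$ gives a diffeomorphism of $W$ rel boundary, and an automorphism $g_u$ of $\cS(W;L)$ for every link $L$. Cuts are allowed, if they and $*$ lie outside the handle slab. The map $g_u$ commutes with cobordism maps up to sign, and it is the translation operator $u$ if $L$ misses the handle slab.
\item A class $\beta\in H_2(W;\Q)$ has $\ell_\beta|_{\Lambda_0}=0$ if and only if it comes from $H_2(\partial W;\Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend the loop $u$ to an isotopy of $\partial N$ by fiberwise translations, supported in the handle slab. Its final map $\psi$ is the identity near the handles, so it extends over $W$. On $\partial W$ it is a product of twists along fibers. Up to isotopy in the surgered slab, such a product is determined by an element of $H_1(T)$, and this element depends linearly on $u$. Let $\Lambda_0$ be the kernel.

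For $u\in\Lambda_0$, apply the isotopy of $\partial N$ to $L$ and all cables, and then move $\psi(L)$ back to $L$ by an isotopy from $\psi|_{\partial W}$ to the identity. This defines $g_u$, and (1) follows from (K2).

The map $\beta\mapsto\ell_\beta$ is injective on $H_2(W;\Q)/F$, and the functionals that vanish on $\Lambda_0$ form a space of dimension at most two. Classes from $\partial W$ are fixed by diffeomorphisms rel boundary, so they give such functionals. Since $W$ is simply connected, they span a two-dimensional subspace of $H_2(W;\Q)/F$. This proves (2).
\end{proof}

\section{Cutting links in the $3$-torus}\label{sec:cut}

From now on $n\ge2$. Let $W_1\subset W$ be the part containing the first twelve critical points. Both $\partial W_1$ and $\partial W$ are $3$-tori. They share a slab $T\times[-1,1]\subset\partial N$, which we choose to be disjoint from the handle slab. We write $Y$ for either $3$-torus, and we extend the product structure of the slab to an identification $Y=T\times S^1$.

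For $\partial W$ we use the product structure of $\nu(T)$. Let $c=\{o\}\times S^1\subset\partial W$ have the product framing, and let $X'$ be the result of attaching a $2$-handle to $W$ along $c$. Then $E(n)$ is obtained from $X'$ by attaching two $3$-handles and a $4$-handle.

Fix a point $*\in T\times\{0\}$ far from $a\cup b$. We arrange that $*$ and a neighborhood of $(a\cup b)\times[-1,1]$ lie in $\partial B^4$. Choose heights $0=s_0<s_1<s_2<\cdots<1$ and small disks $B_1\supset B_2\supset\cdots$ around $o$. For $j\ge1$, set
\[
Y_j=Y\setminus\big((T\setminus B_j)\times(-s_j,s_j)\big).
\]
This is a thickened torus whose two sides are joined by a thin vertical tube. Let $K_j\subset\partial Y_j$ be the boundary of the two \emph{rectangles}
\[
(a\setminus B_j)\times[-s_j,s_j]\quad\text{and}\quad(b\setminus B_j)\times[-s_j,s_j],
\]
framed by the rectangles. Let $D_j$ be a horizontal disk slightly larger than $B_j$, at a height between $s_{j-1}$ and $s_j$. This is a cut through which pass $c$ and the vertical sides of $K_i$ for $i\ge j$. Let $Y_j^+$ be a small neighborhood of $Y_j\cup D_j$.

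The union of $Y_j$ and the thickened rectangles is the complement of a ball around $*$. After surgery along $K_j$, pushed slightly out of $Y_j$, the rectangles can be replaced by meridian disks of the surgery. So the inclusion of $Y_j$ extends to an embedding $\iota_j$ of $Y\setminus\{*\}$ into the surgered $Y_j^+$, missing $\partial D_j$. In other words, a link can be isotoped in $Y\setminus\{*\}$ without crossing $\partial D_1,\dots,\partial D_j$, if it slides over $K_j$ whenever it would cross a rectangle. We let $\iota_0$ be the inclusion.

For a labeling $\epsilon\in\{P,1,\bar P\}^m$ of the cuts $D_1,\dots,D_m$, define
\[
\cS_m(\epsilon)=\cS(W;\,\omega c\cup\omega K_1\cup\cdots\cup\omega K_m;\,\epsilon).
\]
Informally, each label $P$ removes one fiber from $E(n)$. Let
\[
\cK_m=\ker\big(\cS_m(1,\dots,1)\to\cS_m(\bar P,\dots,\bar P)\big).
\]
Cap off the copies of $K_1$ by their rectangles, then those of $K_2$, and so on. An annulus becomes a sphere bounding a ball, so this gives a map of bidegree $(0,0)$
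\[
\pi:\cS_m(1,\dots,1)\to\cS(X').
\]
Up to sign, capping off turns an isotopy performed through $\iota_j$ into the same isotopy in $Y$.

For $v\in H_1(\partial W_1)$, translation of the $3$-torus $\partial W_1$ along $v$ is a loop of diffeomorphisms. It gives an operator $\tau_v$ on $\cS(W_1;L)$ that commutes with all cobordism maps, and hence an operator on $\cS(X')$. We call $v$ \emph{horizontal} if it lies in $H_1(T)$.

\begin{prop}\label{prop:cut}
For every homogeneous $w\in\cS(X')$, there are nonhorizontal classes $v_1,\dots,v_p$, an integer $m$, and an element $w'\in\cK_m$ of the same bidegree as $w$, such that
\[
\pi(w')=\pm(\tau_{v_1}-1)\cdots(\tau_{v_p}-1)\,w.
\]
\end{prop}

\begin{proof}
Take $Y=\partial W_1$. For a link $L\subset Y\setminus\{*\}$, let $\cM_m(L)$ and $\bar\cM_m(L)$ be the modules
\[
\cS(W_1;\,\iota_m(L)\cup\omega K_1\cup\cdots\cup\omega K_m)
\]
with all cuts labeled $1$ and $\bar P$, respectively. The following \emph{moves} are defined on both, compatibly with the map $\cM_m\to\bar\cM_m$.
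\begin{enumerate}
\item[(a)] Isotope $L$ in $Y\setminus\{*\}$.
\item[(b)] If $L\subset Y_{m+1}$, pass from $m$ to $m+1$, using no copies of $K_{m+1}$. For $\bar\cM$, follow this by $1\to\bar P$ at the new cut.
\item[(c)] Apply $\tau_v-1$, where $v$ is not horizontal and the translates of $L$ miss $*$.
\end{enumerate}
Call $L$ \emph{removable} if, for every $m$, some sequence of moves induces the zero map on $\bar\cM_m(L)$. We claim that every link is removable.

Suppose that $L$ consists of parallel linear curves of class $v$. If $v$ is horizontal, move $L$ off the slab and apply (b). No strand passes through $D_{m+1}$, so $\bar P=0$ there. If $v$ is not horizontal, then translation along $v$ is a constant movie, and (c) is zero.

Next suppose that both resolutions $L_0,L_1$ of a crossing of $L$ are removable. The three links differ along a thin band, and any sequence of moves for one of them extends to all three. Indeed, an isotopy carries the band along. Before a move (b), we can push the band into $Y_{m+1}$, whose complement is a neighborhood of a graph. Before a move (c), we can perturb the band so that its translates miss $*$. The extended moves commute with the exact triangle up to sign. So the moves for $L_0$ send $\bar\cM_m(L)$ into the image of the module of $L_1$, which is then killed by further moves. Thus $L$ is removable. The same argument, with the birth and death of a circle, shows that adding a split unknot preserves removability.

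Now let $L$ be any link. Project it generically to $T$ and resolve all crossings. Each resulting link projects onto a multicurve, which misses some essential curve in $T$. After an isotopy, the link therefore lies in $T'\times I$ for a linear torus $T'\subset Y$. Project it to $T'$ and resolve all crossings again. The resulting links consist of parallel linear curves and split unknots. This proves the claim.

Represent $w$ in $\cM_0(L)=\cS(W_1;L)$, where $L$ is a cable of $c$ and of the remaining handles of $W$. This link lies in every $Y_m$. Apply a sequence of moves that kills $\bar\cM_0(L)=\cM_0(L)$. Then undo all the isotopies (a) by one further move (a). We obtain an element of $\cM_m(L)$ that dies in $\bar\cM_m(L)$, and we let $w'$ be its image in $\cS_m(1,\dots,1)$. After capping off, each move (b) becomes the identity, and the moves (a) commute with the $\tau_v$ and cancel. This gives the formula.
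\end{proof}

\section{Exotic closed $4$-manifolds from Khovanov homology}\label{sec:exotic}

In this section we bound the degrees in $\cK_m$ and prove the main theorems. Fix a class $\beta_1\in H_2(W)$ with $\beta_1^2=0$ that is not in the radical of the intersection form.

Take $Y=\partial W$. For $v\in\{a,b\}$, the translates of $Y_j^+$ along $v$ miss $*$. Performing this loop through $\iota_{j-1}$ moves $c$ and all $K_i$ and $D_i$ with $i\ge j$. The moving cuts stay above the height $s_{j-1}$, so they do not meet the other cuts. We obtain an operator $y_{j,v}$ on every $\cS_m(\epsilon)$.

Let $\Gamma$ be the free group on the $y_{j,v}$ and the $g_u$ with $u\in\Lambda_0$, and define
\[
\ell(g_u)=\ell_{\beta_1}(u),\qquad\ell(y_{j,v})=0.
\]
By Lemma~\ref{lem:MW}(2), $\ell$ is nonzero. If $\beta\in H_2(W)$ and $\ell_\beta|_{\Lambda_0}$ is a multiple of $\ell_{\beta_1}|_{\Lambda_0}$, then the same lemma shows that $\beta$ is a multiple of $\beta_1$ plus a boundary class. Hence
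\begin{equation}\label{eq:isotropic}
\beta^2=0.
\end{equation}
So Proposition~\ref{prop:disk} applies to $\cS(W)$ with $h_0=0$, using only the $g_u$.

\begin{lem}\label{lem:conn}
If some entry of $\epsilon$ is $P$, then $\cS_m(\epsilon)$ is negligible for $h>0$.
\end{lem}

\begin{proof}
Each cut gives an exact sequence
\begin{equation}\label{eq:les}
\cS_m^h(\dots,P,\dots)\to\cS_m^h(\dots,1,\dots)\to\cS_m^h(\dots,\bar P,\dots)\to\cS_m^{h+1}(\dots,P,\dots).
\end{equation}
By induction on the number of entries $\bar P$, we may assume that there are none. Let $j_1<\dots<j_p$ be the cuts labeled $P$, and erase the others. We only use the operators $g_u$ and $y_{j_i,v}$. We remove the remaining cuts one at a time, starting with $D_{j_p}$.

The annulus $(a\setminus\{o\})\times S^1$ becomes a sphere after surgery along $c$, and so does the annulus for $b$. The curves $K_j$ are concentric circles on these two spheres. The complement of a rectangle of $K_{j_p}$ in its sphere is a disk in the surgered $Y_{j_p}$, and it misses the boundaries of all remaining cuts. Shrinking along these disks turns all copies of $K_j$ with $j\ge j_p$ into split unknots. This isotopy takes place in the surgered $Y_{j_p}^+$, so it commutes with our operators. We may therefore delete these curves.

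Now only the cable of $c$ passes through $D_{j_p}$. Our operators preserve its number of strands, so we may fix that number. By Lemma~\ref{lem:terms}, we may replace $P$ by one of its terms, since these lie in degrees $h\le0$. A term has no through-strands, so it turns the cable into split unknots, which we delete.

Suppose that $D_{j_{i+1}}$ has been removed, and that what remains in $Y_{j_{i+1}}^+$ lies on fibers. The strands through $D_{j_i}$ belong to the copies of $K_j$ with $j_i\le j<j_{i+1}$. None of our operators slides anything over these curves any longer, so we may fix the numbers of copies. Isotope them all to parallel copies of $K_{j_i}$ on the surface $\partial Y_{j_i}$, which consists of two punctured tori joined by a tube. Again we may replace $P$ by a term, drawn on the tube. The result is a multicurve on $\partial Y_{j_i}$ that misses a meridian of the tube. So it is isotopic in $Y_{j_i}^+$ to a pair of multicurves
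\[
\gamma_i^\pm\subset T\times\{\pm s_{j_i}\},
\]
framed by the fibers. When all cuts have been removed, the copies of $K_j$ with $j<j_1$ bound rectangles that miss the $\gamma_i^\pm$, and we delete them too.

Up to split unknots, we are left with $\cS(W;G)$, where $G$ is the stack obtained by pushing the essential components of the $\gamma_i^\pm$ to distinct fibers. The operator $g_u$ translates the handles, and $y_{j_i,v}$ translates all $\gamma^\pm_k$ with $k\ge i$ along $v$.

Let $\beta\in H_2(W,G)$ be such that $\ell_\beta$ is a multiple of $\ell$ on our operators, and let $\lambda_i^\pm\in H_1(T)$ be the class of its boundary on $\gamma_i^\pm$. Since $\ell_\beta$ vanishes on all $y_{j_i,v}$, we have $\lambda_i^++\lambda_i^-=0$ for every $i$. So the oriented link $G$ bounds in the slab. Its self-linking number there is the sum of the intersection numbers of all pairs of components, ordered by height. This sum is zero, because the canceling pairs $\gamma_i^\pm$ are nested. Hence $\beta$ has the same square as the class in $H_2(W)$ obtained by capping it off in the slab, which is zero by \eqref{eq:isotropic}. Proposition~\ref{prop:disk}, with $h_0=0$, finishes the proof.
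\end{proof}

The two spheres $S_a,S_b\subset\partial X'$ in this proof are the attaching spheres of the $3$-handles. Let $A_a$ and $A_b$ be the operators on $\cS(X')$ that add undotted copies of them, and set
\[
\bar\cS=\cS(X')/(\operatorname{im}A_a+\operatorname{im}A_b).
\]
Under $\pi$, the operator $y_{j,v}$ becomes the translation of $c$ in $\partial W$. This translation, the $g_u$, and the $\tau_v$ all commute with $A_a$ and $A_b$ up to sign, so they act on $\bar\cS$.

\begin{prop}\label{prop:kernel}
For $\delta<0$, the image of $\cK_m^{0,\delta}$ in $\bar\cS$ is negligible.
\end{prop}

\begin{proof}
We work in bidegree $(0,\delta)$ and modulo negligible modules. Let $\epsilon_j$ have $P$ in the $j$th entry and $1$ elsewhere. We claim that the kernel of
\[
\cS_m(1,\dots,1)\to\cS_m(\bar P,\dots,\bar P,1,\dots,1),
\]
with $j$ entries $\bar P$, is the sum of the images of $\cS_m(\epsilon_1),\dots,\cS_m(\epsilon_j)$. Indeed, the image of an element of this kernel in the module with $j-1$ entries $\bar P$ comes from $\cS_m(\bar P,\dots,\bar P,P,1,\dots,1)$. By \eqref{eq:les} and Lemma~\ref{lem:conn}, $\cS_m(\epsilon_j)$ surjects onto this module in degree $h=0$. The claim follows by induction on $j$. So it suffices to show that the image of each $\cS_m(\epsilon_j)$ in $\bar\cS$ is negligible. For this we use only the $g_u$.

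As in the proof of Lemma~\ref{lem:conn}, we turn all copies of the $K_i$ into split unknots. We use the rectangles for $i<j$, and the complementary disks for $i\ge j$. A term of $P$ then contributes a sum of copies of $\cS(W)$, which is negligible for $h>0$. So by Lemma~\ref{lem:terms}, in degree $h=0$ we need only consider classes that come from the degree $0$ term of $P$.

Under $\pi$, such a class is a sum of elements of $\cS(W)$, each with some possibly dotted components added. These components are of three kinds:
\begin{itemize}
\item annuli bounded by copies of $c$;
\item spheres bounding balls, from the $K_i$ with $i<j$;
\item parallel copies of $S_a$ and $S_b$, from the $K_i$ with $i\ge j$.
\end{itemize}
The first two kinds only multiply by elements of $R$. Two dots on one component equal $t$, and undotted copies of $S_a$ and $S_b$ give zero in $\bar\cS$. Once-dotted spheres have bidegree $(0,0)$, and they commute with the $g_u$ up to sign. So these classes lie in a sum of images of $\cS^{0,\delta}(W)$, which is negligible by Proposition~\ref{prop:disk}.
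\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first describe $\mathcal L=\bar\cS/(t-1)$. The classes $S_a,S_b\in H_2(X')$ are independent, and the quotient by them is $H_2(E(n))$. By (K4), $A_ae_\beta$ is a combination of $e_{\beta+S_a}$ and $e_{\beta-S_a}$ with nonzero coefficients, and similarly for $A_b$. So $\mathcal L$ is graded by $H_2(E(n))$. Each graded piece is nonzero: the relations identify basis vectors, up to scalars, along the edges of square grids, and $A_aA_b=\pm A_bA_a$ says that these identifications are consistent around each square. Our operators permute the graded pieces according to their action on $H_2(E(n))$.

The curves $a$ and $b$ are vanishing cycles on both sides of $\partial W_1$, since $n\ge2$. Joining thimbles gives spheres $\Sigma_a,\Sigma_b\subset W$ of square $-2$ that meet $\partial W_1$ in $a$ and $b$. Pairing with these spheres and with a section shows that $H_2(\partial W_1)\to H_2(E(n))$ is injective. Orient the torus $R_b=b\times S^1\subset\partial W_1$ so that $\Sigma_a\cdot R_b=1$, and let
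\[
\mathcal B=\{\,[\Sigma_a]+[R_b]+a\times v\;:\;v\in H_1(\partial W_1)\,\}\subset H_2(E(n)),
\]
where $a\times v$ is the torus swept out by translating $a$ along $v$. Every class in $\mathcal B$ comes from $H_2(W)$, has square zero, and meets $R_b$ once algebraically.

Suppose that $\cS_0^2(E(n);\Q)=0$. The manifold $X'$ is the complement of a neighborhood of a wedge of two circles in the simply connected manifold $E(n)$. So it is the boundary sum of $E(n)\setminus\operatorname{int}B^4$ and two copies of $S^2\times D^2$. By the K\"unneth formula \cite[Theorem 1.4]{MN}, $\cS_0^2(X';\Q)=0$. Then (K5) shows that $t$ is surjective on $\cS(X')$.

Choose a homogeneous element of $\cS(X')$ whose image in $\mathcal L$ has a nonzero component at a class in $\mathcal B$. It has $h=0$ by (K4). Dividing it by a power of $t$ does not change its image in $\mathcal L$, and it gives such an element $w$ with $\delta<0$.

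Apply Proposition~\ref{prop:cut} to $w$. If $v$ is not horizontal, then $\tau_v$ shifts $\mathcal B$ by a nonzero multiple of $a\times v$, which has infinite order. So $\tau_v-1$ is injective on the sum of the pieces of $\mathcal L$ indexed by $\mathcal B$. Hence the image of $w'\in\cK_m^{0,\delta}$ in $\mathcal L$ has a nonzero component at some $\beta_1\in\mathcal B$.

Use a lift of $\beta_1$ to $H_2(W)$ to define $\ell$. By Proposition~\ref{prop:kernel}, a product of binomials kills the image of $w'$ in $\mathcal L$. Now, translations of $c$ act trivially on $H_2(E(n))$, since the tori that they sweep out bound in $\nu(T)$. So an element $u\in\Gamma$ shifts the coset $\beta_1+\Z F$ by a fixed nonzero multiple of $\ell(u)F$. Every binomial is therefore injective on the sum of the pieces of $\mathcal L$ indexed by this coset. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
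Over $\Q$, the module of a connected sum is the tensor product of the modules of the summands \cite[Theorem 1.4 and Corollary 7.3]{MN}, and $\cS_0^2(\overline{\CP};\Q)\neq0$ \cite{MN,RW}. So $\cS_0^2(X;\Q)\ne0$ by Theorem~\ref{thm:main}. A sphere of positive self-intersection would force this module to vanish \cite[Theorem 1.4]{RW}, and both $\CP$ and $S^2\times S^2$ contain such spheres. This proves (1).

If $X$ is not spin, then its intersection form is odd and indefinite. By Freedman's theorem \cite{Fr}, $X$ is homeomorphic to $p\CP\#q\overline{\CP}$ with $p>0$. The module of that manifold vanishes, which proves (2).

Finally, by \cite[Corollary 1.5]{RW}, a knot that bounds a $0$-framed disk in a punctured $4$-manifold with nonzero module has negative maximal Thurston--Bennequin number. A nullhomologous disk is $0$-framed, which proves (3).
\end{proof}

\end{document}
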